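\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=1.02in,top=1.0in,right=1.02in,bottom=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ddiv}{div}
\newcommand{\sO}{\mathcal O}
\newcommand{\sG}{\mathcal G}
\newcommand{\sJ}{\mathcal J}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}

\begin{document}
\title[Abelian varieties and large fundamental groups]{On the characterization of abelian varieties by the fundamental group in characteristic $p>0$}
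\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a normal projective variety over an algebraically closed field of characteristic $p>0$ whose \'etale fundamental group is generically large. We prove that $\kappa(K_X)\geq 0$, and that if $\kappa(K_X)=0$, then a finite \'etale cover of $X$ is birational to an abelian variety. We also describe the Iitaka fibration in every Kodaira dimension.
\end{abstract}

Kawamata and Viehweg \cite{KV80} proved that a smooth complex projective variety of maximal Albanese dimension and Kodaira dimension $0$ is birational to an abelian variety. In characteristic $p>0$, Hacon and Patakfalvi \cite{HP16} obtained this for normal varieties, under restrictions on the Albanese morphism. For smooth varieties the restrictions were removed by Hacon, Patakfalvi and Zhang \cite{HPZ19}. Baudin \cite{Bau25} gave effective versions when the Albanese variety has no supersingular factor.

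Maximal Albanese dimension is a condition on the \emph{abelianized} fundamental group: it says that every curve through a very general point has infinite image there. We replace it by the same condition on the whole \'etale fundamental group. Call a closed point of a normal projective variety $X$ \emph{good} if it is smooth and, for every curve $C$ through it, the image of $\pi_1(C^{\rm norm})\to\pi_1(X)$ is infinite. Following Koll\'ar, we say that $\pi_1(X)$ is \emph{generically large} if very general points are good, after extending the ground field to an uncountable algebraically closed one. Over $\mathbb C$, Koll\'ar \cite[Chapter 4]{Kol95} conjectured that this condition suffices for the characterization of abelian varieties. When a linear representation detects the largeness, there are proofs based on harmonic maps; see \cite{CDY25,DY24}. We prove the characteristic $p$ statement, with no assumption on the group or on the singularities. Below, $\kappa(K_X)$ is the Iitaka dimension of the Weil divisor $K_X$.

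\begin{theorem}\label{t1}
Let $X$ be a normal projective variety over an algebraically closed field $k$ of characteristic $p>0$, such that $\pi_1(X)$ is generically large. Then $\kappa(K_X)\geq0$. If $\kappa(K_X)=0$, then $X$ has a finite \'etale cover whose Albanese morphism is birational.
\end{theorem}

If $X$ has maximal Albanese dimension, no cover is needed. That case, recorded in \eqref{lem:HPZ}, follows from the argument of \cite{HPZ19} and is an input to our proof. We prove \eqref{t1} by induction, together with the following statement.

\begin{theorem}\label{t2}
Let $X$ be a normal projective variety over $k$ with $\pi_1(X)$ generically large. There are a birational morphism $X_1\to X$ and a fibration $g:X_1\to Z$ of normal projective varieties such that
\begin{enumerate}
\item $mK_{X_1}-g^*H_Z$ has a section for some $m>0$ and some ample $H_Z$,
\item the normalization of the reduced geometric generic fiber of $g$ has a finite \'etale cover whose Albanese morphism is birational, and
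\item $h^0(mK_{X_1}+H)=O(m^{\dim Z})$ for every divisor $H$.
\end{enumerate}
In particular, if $X$ is smooth, then $g$ is its Iitaka fibration, and $\kappa(X)$ equals the numerical dimension $\kappa_\sigma(X)$.
\end{theorem}

We obtain no effective bounds. We also do not settle the question in \cite{HPZ19} of whether $\kapp(X)=0$ and $b_1(X)=2\dim X$ alone characterize abelian varieties birationally.

\medskip
\noindent{\bf Outline of the proof.} Let $L(X)$ be the field of rational functions whose poles are numerically bounded by a multiple of $K_X$. If $L(X)\neq k$ on every model, this field defines a fibration, and we apply induction to the fibers. A reduction of this type is due to Campana and Peternell \cite{CP11} over $\mathbb C$.

If $L(X)=k$, we show that $\pi_1(X)$ has finite rank. The main point is a bound for $\dim H^1(W,\bF_\ell)$ that is independent of the cover $W\to X$ and of the prime $\ell\neq p$. From $H^1(W,\bF_\ell)$ we build a cover $Y\to W^r$ that splits over $r$ partial diagonals whose tangent spaces span that of $W^r$. A Wronskian argument shows that sections on $Y$ cannot vanish much more than sections on $W$. This bounds the volume of $Y$, and hence its degree. The prime $p$ is handled by $p$-adic cohomology. Finally, weights and companions show that finite rank forces a cover of $X$ to have maximal Albanese dimension.

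\section{Proof of the main result}

A \emph{cover} is connected, finite and \'etale. A \emph{model} of $X$ is a normal projective variety with a birational morphism to $X$. Divisors are Weil divisors, and sections are computed on the smooth locus. A divisor $D$ is \emph{pseudo-effective} if $D+\epsilon H$ is $\bQ$-linearly equivalent to an effective divisor for $H$ ample and all rational $\epsilon>0$.

Generic largeness is equivalent to the following. If $\Omega\supseteq k$ is algebraically closed and $C\to X_\Omega$ is a nonconstant map from a smooth projective $\Omega$-curve that dominates $X$, then $\pi_1(C)$ has infinite image. Hence it passes to covers, to models, and to normalized reduced geometric generic fibers.

Until the end of the proof of \eqref{prop:rank}, $k$ is uncountable, $\pi_1(X)$ is generically large, and $n=\dim X>0$. \emph{Very general} means generic over a countable algebraically closed field of definition of all data chosen so far. Two very general points are \emph{conjugate} under an automorphism of $k$ fixing that field.

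The first lemma combines Koll\'ar's use of covers \cite{Kol95} with the trace argument of Musta\c{t}\u{a} and Schwede \cite{MS14}.

\begin{lemma}\label{lem:jets}
Let $y$ be a good point of a normal projective variety $Y$, let $H$ be an ample Cartier divisor, and let $a>0$. There is a Galois cover $Y'\to Y$ such that $H^0(K_{Y'}+H)$ surjects onto $\sO(K_{Y'}+H)/\fm_{y'}^a$ for each $y'$ over $y$.
\end{lemma}

\begin{proof}
Put $D=\dim Y$ and $t=a+D+1$. \emph{We claim that for each closed subset $V$ of a pointed cover of $(Y,y)$, there is a further pointed cover $(Y',y')$ such that $H\cdot C\geq t\mult_{y'}C$ for all curves $C\ni y'$ lying over $V$.} The inequality persists in further covers, so we may assume that $V$ is irreducible, contains the base point, and has dimension $d>0$. The fundamental group of $V^{\rm norm}$ has infinite image. So the components $V'\ni y'$ over $V$ have arbitrarily large degree in suitable Galois covers, while their multiplicities at $y'$ stay bounded. Once $H^d\cdot V'>t^d\mult_{y'}V'$, some nonzero section of some $mH|_{V'}$ lies in $\fm_{y'}^{mt}$. Curves not contained in its zero locus satisfy the inequality, and we apply induction on $d$ to the zero locus.

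Take $V=Y$. By Serre vanishing on the blow-up of $y'$, for $q=p^e\gg0$ the sections of $K_{Y'}+qH$ realize all jets modulo $\fm_{y'}^{(a+D)q}\subseteq(\fm_{y'}^a)^{[q]}$. Apply the trace $F^e_*\sO(K_{Y'}+qH)\to\sO(K_{Y'}+H)$, which is surjective at $y'$, and pass to the Galois closure.
\end{proof}

On the smooth locus of a $D$-dimensional variety, the bundle $J^{a-1}(\sG)$ of principal parts of a vector bundle $\sG$ satisfies
\begin{equation}\label{eq:det}
\frac{c_1(J^{a-1}(\sG))}{\rk J^{a-1}(\sG)}\sim_\bQ\frac{c_1(\sG)}{\rk\sG}+\frac{a-1}{D+1}K .
\end{equation}
A coherent sheaf that is generically generated by sections on some cover has $\bQ$-effective first Chern class. Taking $\sG=\sO(K_X+H)$ and $a\to\infty$, we see that $K_X$ is pseudo-effective.

\begin{defn}
Let $L(X)$ be the set of $h\in k(X)$ such that $cK_X-(h)_\infty$ is pseudo-effective for some $c>0$, where $(h)_\infty$ is the divisor of poles.
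\end{defn}

This is a subfield, and it is algebraically closed in $k(X)$. If $X'\to X$ is a cover, the coefficients of the characteristic polynomial of any $h\in L(X')$ lie in $L(X)$. If $X_1$ is a model, then $L(X_1)\subseteq L(X)$. So the condition $L(X)=k$ passes to covers and models. The next lemma replaces a theorem of Campana and P\u{a}un \cite{CP19}.

\begin{lemma}\label{lem:forms}
If $L(X)=k$, then $h^0(X_{\rm reg},\Omega^i)\leq\binom ni$ for all $i$.
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_m$ be a maximal set of $k(X)$-independent $i$-forms, and let $\sum h_j\omega_j$ be any other $i$-form. Then $\omega_1\wedge\dots\wedge\omega_m\in\wedge^m(\Omega^i)$ vanishes along $M=(h_j)_\infty$, so $\sO(M)\subseteq\Omega^{\otimes N}$ for $N=im$. Put $\sG=F^e_*\sO(K_X+H)$, so that
\[
c_1(\sG)/\rk\sG\sim_\bQ\tfrac12K_X+p^{-e}(H+\tfrac12K_X).
\]
As $\Omega\otimes\sG\subseteq J^1(\sG)$, we have $\sO(M)\otimes\sG^{\otimes N}\subseteq J^1(\sG)^{\otimes N}$. By \eqref{lem:jets}, the quotient has $\bQ$-effective first Chern class. Divide this class by $(\rk\sG)^N$, use \eqref{eq:det}, and let $e\to\infty$. We find that $cK_X-M$ is pseudo-effective for some $c$. Hence $h_j\in k$.
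\end{proof}

\begin{notation}
A \emph{polarization} of a normal projective variety $W$ is a pair $(P,\eta)$, where $P$ is a big effective divisor, $\eta\in\bQ_{>0}$, and $\eta P-K_W$ is $\bQ$-effective. A good point is \emph{admissible} if it lies outside $P$ and outside the stable base loci of $\eta P-K_W$ and of $P-\epsilon H$, for some ample $H$ and $\epsilon>0$.

Let $V\subseteq W$ be a subvariety of dimension $d$ containing an admissible point, and let $y\in V$ be very general. Let $R_N(V)$ be the image of $H^0(W,NP)$ in $k(V)$. For $0<\lambda\leq\infty$ put
\[
\tau(V)=\sup_{N,\ 0\neq s\in R_N(V)}\frac{\ord_ys}{N},\qquad
v_\lambda(V)=\lim_{N\to\infty}\frac{\dim\big(R_N(V)\bmod\fm_y^{\lceil\lambda N\rceil}\big)}{N^d},\qquad v=v_\infty .
\]
The constants implied by $\lesssim$ and $\asymp$ depend only on $n$.
\end{notation}

Fix local coordinates at $y$ and a monomial order refining the degree, and let $\Delta$ be the Okounkov body of $R_\bullet(V)$. By \cite{KK12}, $v_\lambda(V)$ is the Euclidean volume of $\Delta\cap\{|\alpha|<\lambda\}$, and $d!\,v(V)$ is the limit of the normalized self-intersection numbers of the moving parts. If $V'$ is a component over $V$ in a cover of $W$, then $R_\bullet(V')$ is integral over $R_\bullet(V)$. Therefore
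\begin{equation}\label{eq:mult}
v(V')=\deg(V'/V)\,v(V).
\end{equation}

The next lemma uses differentiation with respect to the point, as in \cite{EKL95}. The numbers $t_i$ play the role of the successive minima of Ambro and Ito \cite{AI20}.

\begin{lemma}\label{lem:box}
Let $V$ and $y$ be as above.
\begin{enumerate}
\item If $U\subseteq V$ passes through $y$ and is smooth there of codimension $e$, then $v_\lambda(V)\leq\min(\lambda,\tau(V))^e\,v_\lambda(U)$.
\item If $0<d\leq n$, there are $t_1\geq\dots\geq t_d>0$ with $\tau(V)\asymp t_1$ and $v_\lambda(V)\asymp\prod_i\min(t_i,\lambda)$. For rational $0<T<t_c$, some $R_N(V)$ contains $c$ elements of order $NT$ at $y$ whose lowest homogeneous forms are a regular sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The span of the lowest forms of the elements of $R_N(V)$ is stable under the Hasse derivatives $\partial^{[\beta]}$.} Indeed, near $y$ the subspaces of elements of order $\geq j$ at a variable point $x$ form a vector bundle. So an element with lowest form $f$ of degree $j$ extends to a family $\sum_{|\alpha|\geq j}c_\alpha(x)(z-x)^\alpha$ of elements of $R_N(V)$. Apply $\partial_x^{[\beta]}$ and set $x=y$. The result has order $\geq j-|\beta|$, and its part of that degree is $\pm\partial^{[\beta]}f$.

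(1) Write $z=(z',z'')$ with $U=\{z'=0\}$, and $f=\sum z'^\beta f_\beta(z'')$. Then $f_\beta=(\partial^{[\beta]}f)|_{z'=0}$ is zero or a lowest form of $R_N(U)$. Now count dimensions.

(2) If $z^\alpha$ is a leading monomial of $R_N(V)$, then so is each $z_i^{\alpha_i}$. Hence, if $t_i$ is the maximum of $\alpha_i$ on $\Delta$, then $\Delta$ lies between the simplex and the box with sides $t_i$. Relabel the coordinates so that the $t_i$ decrease. For the last assertion, take elements with leading monomials $z_1^{NT},\dots,z_c^{NT}$.
\end{proof}

Our main tool converts a drop in the multiplicity of a section along a subvariety $B$ into a very singular section that is nonzero on $B$.

\begin{lemma}\label{lem:wronskian}
Let $(P,\eta)$ be a polarization of $Y$, let $D=\dim Y$, and let $y$ be admissible. Let $y\in B\subseteq U$ be subvarieties, with $U$ smooth at $y$ of codimension $e$. Let $0<\delta\leq1$ and $s\in H^0(NP)$. Suppose that $s|_U$ has order $t>0$ at $y$, and order at most $(1-\delta)t$ along $B$. Assume one of the following.
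\begin{enumerate}
\item $U=Y$. In this case put $\theta=0$.
\item $B$ is smooth at $y$, and $s_1,\dots,s_e\in H^0(N_0P)$ have order $\geq T$ along $U$ and generate an ideal $\fb$ such that $\sO_{Y,y}/\fb$ is an iterated extension of $\lambda\leq(1+\delta/12)T^e$ copies of $\sO_{U,y}$. In this case put $\theta=DN_0/T$.
\end{enumerate}
Then there are $N'>0$ and $s'\in H^0(N'P)$, not vanishing on $B$, such that the order at $y$ of $s'$ in case $(1)$, or of $s'|_B$ in case $(2)$, is at least
\[
\frac{\delta^2N'}{25\,(N/t+\theta+\eta)} .
\]
\end{lemma}

\begin{proof}
We replace $s$ by high powers, and all asymptotics refer to this. Put $a=Dt$, $w=\lfloor\delta t/2\rfloor$ and $R=\binom{a-1+D}{D}\sim a^D/D!$.

We treat case (2) first. Let $\mathfrak o$ be the valuation ring of $\ord_y$ on $k(B)$, with uniformizer $\pi$. Let $I$ be the ideal of the diagonal, and put
\[
\sJ=(\mathfrak o\otimes_k\sO_{Y,y})/I^a,\qquad \mathcal P_j=(\mathfrak o\otimes_k\sO_{U,y})/I^j,\qquad h(j)=\rk\mathcal P_j,
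\]
with $\mathcal P_j=0$ for $j\leq0$. Thus $\sJ$ is free of rank $R$. The $s_i$ form a regular sequence. So the $\fb$-adic filtration of $\sO_{Y,y}$ has a refinement with factors $\sO_{U,y}$, generated by elements $f_\iota=s_1^{\beta_1}\cdots s_e^{\beta_e}u_m$. Here $\iota=(\beta,m)$, and $u_1,\dots,u_\lambda$ are sections of a fixed multiple of $P$. Let $M_\iota$ be the factors of the induced filtration of $\sJ$. Since $f_\iota\in I^{T|\beta|}$, the module $M_\iota$ is a quotient of $\mathcal P_{a_\iota}$, where $a_\iota=a-T|\beta|$. Put $d_\iota=h(a_\iota)-\rk M_\iota$. For $0\leq j\leq a$ we have
\begin{equation}\label{eq:sum}
\sum_\iota h(a_\iota-j)=\frac{\lambda}{T^e}\cdot\frac{(a-j)^D}{D!}+o(R).
\end{equation}
As $\sum\rk M_\iota=R$, this gives $\lambda\geq T^e$ and $\sum d_\iota\leq(\delta/12+o(1))R$.

Let $\rho_\iota=\rk(sM_\iota)$. The order of $s|_U$ along $B$ is at most $t-2w$, so $\rho_\iota\geq h(a_\iota-t+2w)-d_\iota$. On the other hand $s|_U\in(I,\pi)^t$, so $sI^{a_\iota-t+w}\subseteq\pi^w\mathcal P_{a_\iota}$. Hence the image of $sM_\iota$ in $M_\iota/\pi^w$ is generated by $h(a_\iota-t+w)$ elements.

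Take the cover $Y'$ of \eqref{lem:jets}. For each $\iota$, form $\rho_\iota$ sections $f_\iota sb$ and $\rk M_\iota-\rho_\iota$ sections $f_\iota b$, with a new general $b\in H^0(K_{Y'}+H)$ each time. These are $R$ sections of $K_{Y'}+H+N_1P$, where $N_1=N+t\theta+O(1)$. Let $\sigma$ be the determinant of their $(a-1)$-jets. Since the $b$ realize all jets, $\sigma$ is nonzero on every component over $B$. At each point over $y$ the matrix is block triangular. By the previous paragraph and \eqref{eq:sum}, the $\pi$-adic order of $\sigma$ there is at least
\begin{align*}
w\sum_\iota\big(h(a_\iota-t+2w)-h(a_\iota-t+w)-d_\iota\big)
&\geq wR\Big(\frac wt\Big(1-\frac1D\Big)^{D-1}-\frac\delta{12}-o(1)\Big)\\
&\geq\Big(\frac1{20}-o(1)\Big)\delta^2tR .
\end{align*}
By \eqref{eq:det}, the class of $\sigma$ is $R\big(K_Y+H+N_1P+\frac{a-1}{D+1}K_Y\big)$. After adding an effective $\bQ$-divisor that misses $y$, it becomes $R\,(N+t\theta+t\eta+O(1))P$. A power of the norm of $\sigma$ therefore gives $s'$.

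In case (1), let $\mathfrak o$ be the valuation ring of $\ord_y$ on $k(Y)$. Use the single block $\sJ$, and let $\rho$ be the rank of $s$ on the jets at the generic point of $B$. The same computation applies.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $W$ be a cover of $X$ with a polarization $(P,\eta)$, and let $x\in W$ be very general. Let $Z(\theta)$ be the common zero locus of all $s\in H^0(NP)$, $N>0$, with $\ord_xs\geq\theta N$. Suppose that $\theta\leq1/\eta$, and that $V\ni x$ is a component of $Z(\theta)$ of codimension $e>0$ contained in $Z(\theta/200)$. Then $\theta^ev_\theta(V)\lesssim v_\theta(W)$ and $\theta^ev(V)\lesssim v(W)$.
\end{lemma}

\begin{proof}
A section $s\in H^0(NP)$ with $\ord_xs\geq\theta N$ has order at least $\theta N/2$ along $V$. Otherwise case (1) of \eqref{lem:wronskian}, with $\delta=1/2$, would contradict $V\subseteq Z(\theta/200)$. Finitely many such sections, of a common degree, generate an $\fm_\xi$-primary ideal $\fb$ at the generic point $\xi$ of $V$.

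Let $q=p^f\gg0$, and note that $\fm_\xi^{nq}\subseteq\fm_\xi^{[q]}$. Refining the $\fb$-adic filtration gives a composition series of $\sO_{W,\xi}/\fm_\xi^{[q]}$, whose $q^e$ factors are generated by sections $f_i\in H^0(NP)$ with $N=2nq/\theta+O(1)$. Near a very general $y\in V$, it spreads out to a filtration of $\sO_W/I_V^{[q]}$ with factors $\sO_V$. So if $g_j\in H^0(NP)$ are linearly independent on $V$, then the $f_ig_j$ are linearly independent. If the $g_j$ are independent in $\sO_V/\fm_y^q$, then the $f_ig_j$ are independent in $\sO_W/\fm_y^{[q]}$, and hence in $\sO_W/\fm_y^{nq}$. Let $q\to\infty$ and use part (2) of \eqref{lem:box}.
\end{proof}

\emph{If $T<\tau(W)$ and $T\leq1/\eta$, then such $V$ and $\theta\asymp T$ exist, with $V\subseteq Z(T)$.} Indeed, the $n+1$ nested sets $Z(200^{-i}T)$, $0\leq i\leq n$, have dimension less than $n$ at $x$. So two consecutive ones have the same dimension there, and they share a component.

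\begin{proposition}\label{prop:small}
If $L(X)=k$, then every cover $W$ of $X$ has polarizations for which $\eta\,\tau(W)$ is arbitrarily small.
\end{proposition}

\begin{proof}
Our invariants are homogeneous in $P$, so we may use the $\bQ$-divisors $P_\epsilon=K_W+\epsilon H$, with $\eta=1$ and $N$ divisible. Suppose that there is $0<T\leq1$ with $\tau(W)>T$ for all $0<\epsilon\leq1$. The loci $Z(\theta)$ grow as $\epsilon$ decreases, so the dimensions at $x$ of the $Z(200^{-i}T)$ stabilize. Hence a single pair $(V,\theta)$ satisfies the assumptions of \eqref{lem:cut} for all small $\epsilon$. Thus $v(W)\geq c\,v(V)$, where $c$ denotes positive constants independent of $\epsilon$.

As $V$ contains $x$, it is a very general member of a family covering $W$. Cut the parameter space by very general hyperplanes, and pass to a finite extension. We obtain a smooth morphism $\widetilde W\to S$ with integral fibers and $\dim S=e$, together with a dominant generically finite morphism $\widetilde W\to W$. A very general fiber $\widetilde W_s$ maps birationally onto a conjugate of $V$. Fix \'etale coordinates $z_1,\dots,z_e$ on $S$, and filter $H^0(NP_\epsilon)$ by the lexicographically least exponent in the $z_i-z_i(s)$.

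A basis of the $k(S)$-span of $H^0(NP_\epsilon)$ restricts to linearly independent functions on $\widetilde W_s$. So every graded piece has dimension at most $\dim R_N(V)$, and at least $cN^e$ exponents occur. They lie in a cube of side $O(N)$, uniformly in $\epsilon$. Hence the first coordinate of some exponent is at least $cN$.

Let $W_1$ be the normalization of $W$ in $k(\widetilde W)$. Letting $\epsilon\to0$, we see that $K_W-cM$ is pseudo-effective, where $M\subset W$ is the image of a component of the divisor of zeros of $z_1-z_1(s)$ on $W_1$. All these components are conjugate, so the same holds for each of them. Then the minimal polynomial of $1/(z_1-z_1(s))$ over $k(W)$ has coefficients in $L(W)=k$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:rank}
If $L(X)=k$, then $\dim H^1(W,\bF_\ell)\lesssim1$ for every cover $W$ of $X$ and every prime $\ell\neq p$.
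\end{proposition}

\begin{proof}
Put $r=\ell^2+\ell+1$. Let $M$ be the $r\times r$ matrix indexed by $\mathbb P^2(\bF_\ell)$, with $M_{ij}=1$ if $i\cdot j\neq0$ and $M_{ij}=0$ otherwise. The eigenvalues of $MM^t$ are $\ell$ and $\ell^4$, so $M$ is invertible over $k$. Modulo $\ell$ we have $M_{ij}=(i\cdot j)^{\ell-1}$, so the rank of $M$ over $\bF_\ell$ is at most $\binom{\ell+1}2$. Thus its corank $m$ over $\bF_\ell$ is at least $r/2$.

Let $E$ be the dual of $H^1(W,\bF_\ell)$. Let $Y\to W^r$ be the Galois cover with group $\coker(M:E^r\to E^r)\cong E^m$. For $V\subseteq W$, let $E_V\subseteq E$ be the image of $\pi_1(V^{\rm norm})$.

Put $\Theta=Cr^4$, where $C$ is large in terms of $n$. Let $t_1,\dots,t_n$ be the numbers of \eqref{lem:box} for $W$, and put $t_0=1/\eta$ and $t_{n+1}=0$. By \eqref{prop:small}, we may choose the polarization so that $t_0\geq\Theta t_1$. Polarize $Y$ by the sum of the pullbacks of $P$, with the same $\eta$. Call $c$ a \emph{gap} if $t_c\geq\Theta t_{c+1}$. Both $0$ and $n$ are gaps.

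\smallskip
\emph{Step 1. For each gap $c$ there is a subvariety $V$ of codimension $c$ through a very general point, with $\tau(V)\lesssim t_{c+1}$ and $v(V)\asymp t_{c+1}\cdots t_n$.}

We may assume $0<c<n$. Fix a rational $T\in[t_c/2,t_c)$. By \eqref{lem:box}, $Z(T)$ has codimension at least $c$ at $x$. So \eqref{lem:cut} provides $V$ of codimension $e\geq c$ with $T^ev_T(V)\lesssim v_T(W)$. Put $\mu=t_{c+1}$. By \eqref{lem:box},
\[
T^ev_T(V)\lesssim v_T(W)\asymp(T/\mu)^cv_\mu(W)\leq(T/\mu)^c\mu^ev_\mu(V).
\]
As $v_\mu(V)\leq v_T(V)$ and $T/\mu$ is large, we get $e=c$ and $v_T(V)\asymp v_\mu(V)\asymp t_{c+1}\cdots t_n$. Part (2) of \eqref{lem:box}, applied to $V$, now gives $\tau(V)\lesssim\mu$ and $v(V)=v_T(V)$.

\smallskip
\emph{Step 2. For $0<c<n$, there are $s_1,\dots,s_c\in H^0(N_0P)$ of order $\geq T'\geq N_0t_c/4$ along $V$, whose ideal has colength $\lambda$ at the generic point of $V$, where $(\lambda/T'^c)^r\leq1+1/(12r)$.}

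A very general point of $V$ is conjugate to $x$. At such a point, choose $s_1,\dots,s_c$ of order $N_0T$ as in \eqref{lem:box}. Put $\delta=1/(25nr^2)$. If some $s_i$ had order at most $(1-\delta)N_0T$ along $V$, then case (1) of \eqref{lem:wronskian} would give $\tau(V)\geq\delta^2T/50$. This contradicts Step 1 and the choice of $\Theta$. So we can take $T'=\lceil(1-\delta)N_0T\rceil$. The complete intersection of the $s_i$ has multiplicity $(N_0T)^c$ at the chosen point. Hence $\lambda\leq(N_0T)^c$, which gives the required bound.

\smallskip
\emph{Step 3. Let $c<n$ be a gap, and let $U\subseteq Y$ be a component over $V^r$. Then $\tau(U)\leq50r^3\tau(V)$.}

Choose a new very general point $y\in V$, and $\mathbf y\in U$ over $(y,\dots,y)$. The point $\mathbf y$ is admissible. For each $j$, consider the map $W\to W^r$ whose $i$-th coordinate is the identity if $M_{ij}=1$, and the constant $y$ otherwise. By the definition of $Y$, it lifts to a map $W\to Y$ through $\mathbf y$. Let $B_j\cong V$ be the image of $V$.

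Since $M$ is invertible over $k$, there are formal coordinates $(u^{(1)},\dots,u^{(r)})$ on $U$ at $\mathbf y$, in blocks of length $\dim V$, such that $B_j=\{u^{(i)}=0\text{ for }i\neq j\}$. Let $s\in R_N(U)$ have order $t>0$ at $\mathbf y$. A monomial of degree $t$ occurring in $s$ has degree at least $t/r$ in some block $u^{(j)}$. So $s$ has order at most $(1-1/r)t$ along $B_j$.

Apply \eqref{lem:wronskian} with $\delta=1/r$. If $c=0$, use case (1). Otherwise use case (2), with the $rc$ pullbacks of the sections of Step 2. The resulting section restricts on $B_j$ to a nonzero element of $R_{rN'}(V)$. Therefore
\[
\frac1{25r^2}\leq r\,\tau(V)\Big(\frac Nt+\frac{4nr+1}{t_c}\Big).
\]
Since $\tau(V)\lesssim t_c/\Theta$, it follows that $t/N\leq50r^3\tau(V)$. By semicontinuity, the same bound holds at a very general point of $U$.

\smallskip
\emph{Step 4. Conclusion.} Let $c<c'$ be consecutive gaps, with subvarieties $V$ and $V'$. Let $(y_1,\dots,y_r)\in V^r$ be very general. For each $i$, choose a conjugate $V'_i$ of $V'$ having $y_i$ as a very general point. It has the same $\tau$, the same $v$ and the same group $E_{V'}$. The sections of Step 2 have order at least $N_0t_c/4>N_0\tau(V')$ at $y_i$, so they vanish on $V_i'$. Near $y_i$ their zero set is $V$. Hence $V'_i\subseteq V$.

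Apply part (1) of \eqref{lem:box} to $U$ and a component over $\prod V'_i$. By \eqref{eq:mult} and the K\"unneth formula,
\[
|E_V|^m\,v(V)^r\leq\tau(U)^{r(c'-c)}\,|E_{V'}|^m\,v(V')^r .
\]
There is no gap between $c$ and $c'$, so Steps 1 and 3 give
\[
\big(|E_V|/|E_{V'}|\big)^{m/r}\lesssim\frac{(r^3t_{c+1})^{c'-c}}{t_{c+1}\cdots t_{c'}}\leq r^{3n}\Theta^{n^2}.
\]
Multiplying over all consecutive gaps, we get $\log|E|\lesssim\log r\lesssim\log\ell$.
\end{proof}

We now turn to the fundamental group. The \emph{rank} of a profinite group is the supremum of the minimal numbers of generators of its closed subgroups. We use the following condition.
\begin{itemize}
\item[$(*)$] There is a finite universal homeomorphism $Y/G\to X$, where $Y$ is smooth and projective, and $G$ is a finite group acting faithfully on $Y$.
\end{itemize}
It passes to covers, and it holds on some model of $X$. Indeed, by \cite[Theorem 7.3]{dJ96} there is a purely inseparable alteration $Y/G\to X$, and we normalize a Frobenius twist of $Y/G$ in $k(X)$.

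In the next two proofs we descend all data, including a base point, to a finitely generated field $K$. Its absolute Galois group acts on $\pi_1(X)$. A \emph{Frobenius element} $\phi$ is one attached to a closed point, with residue field $\bF_q$, of a sufficiently small model of $K$. Given finitely many abelian varieties over $K$, such a $\phi$ satisfies a monic integer polynomial on all their \'etale Tate modules, including the $p$-adic ones. The roots of this polynomial have weight $1$, that is, absolute value $q^{1/2}$.

\begin{lemma}\label{lem:p}
Assume $(*)$, and that $h^0(X'_{\rm reg},\Omega^i)$ is bounded over all $i$ and all covers $X'$. Then a Sylow pro-$p$ subgroup of $\pi_1(X)$ has finite rank and solvable Lie algebra.
\end{lemma}

\begin{proof}
\emph{We first claim that $\dim H^i(X,\bQ_p)\leq h^0(X_{\rm reg},\Omega^i)$.} The left side is the multiplicity of the slope $0$ in $H^i_{\rm crys}(Y)^G_\bQ$. It vanishes for $i>\dim X$. For $i\leq\dim X$, it equals the multiplicity of the slope $i$, by Poincar\'e duality and hard Lefschetz \cite{KM74}. By \cite[II.3.5]{Ill79}, this is the $\bZ_p$-rank of the group of $G$-invariant $\omega\in H^0(Y,W\Omega^i)$ with $F\omega=\omega$.

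The map $\pi:Y\to X$ is finite. Over $X_{\rm reg}$ it has a trace $\pi_*$ on de Rham--Witt forms, which commutes with $F$ and satisfies $\pi_*\pi^*=\deg\pi$ \cite[Chapter II]{Gro85}. For $b\gg0$, the form $p^{ib}\omega$ is the pullback of $\omega$ by the $b$-th absolute Frobenius, so generically it comes from $X$. As $W\Omega^i$ is torsion-free, $\pi_*$ embeds our group in $\Lambda=H^0(X_{\rm reg},W\Omega^i)^{F=1}$. The module $\Lambda$ is $p$-adically separated, and $\Lambda/p$ embeds in the space of Cartier-fixed $i$-forms \cite[I.5.7]{Ill79}. This proves the claim.

The claim applies to all covers. So, after replacing $X$ by a cover, $H^*(X',\bQ_p)=H^*(X,\bQ_p)$ for every cover $X'$. Let $\phi$ be a Frobenius element. By constructibility and \cite{KM74}, none of its eigenvalues on $H^i(X,\bQ_p)$, $i>0$, is a root of unity. Choose a Sylow pro-$p$ subgroup of $\pi_1(X)\rtimes\phi^{\widehat\bZ}$. It has the form $\Sigma\rtimes\psi^{\bZ_p}$, where $\Sigma$ is a Sylow subgroup of $\pi_1(X)$ and $\psi$ lifts the $p$-component of $\phi$. The Lefschetz number $u(m)$ of $\psi^m$ on $H^*(X,\bQ_p)$ is analytic near $0\in\bZ_p$. It is not identically zero there, since the term coming from $H^0$ cannot cancel. Hence $\ord_pu(p^j)=O(j)$ as $j\to\infty$.

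Let $X'$ be a characteristic Galois cover. Let $S$ be the centralizer of $\psi^{p^j}$ in the image of $\Sigma$ in the Galois group. As $S$ acts freely on $X'$, the complex $R\Gamma(X',\bZ_p)$ is represented by a bounded complex of finite free $\bZ_p[S]$-modules, and $\psi^{p^j}$ by an $S$-linear endomorphism. So $|S|$ divides $u(p^j)$. Orders of centralizers do not grow in quotients. Thus $\psi^{p^j}$ has $p^{O(j)}$ fixed points on every finite $\psi$-stable quotient of $\Sigma$, uniformly in the quotient.

On an $\bF_p$-vector space of dimension at least $p^j$, the $p^j$-th power of a unipotent operator fixes a subspace of dimension at least $p^j$. So the Frattini quotient of $\Sigma$ is finite. After replacing $\psi$ by a power, we may assume that it acts trivially there. Let $I\subset\bF_p[[\Sigma]]$ be the augmentation ideal, and let $D_i=\Sigma\cap(1+I^i)$. Then $(\psi-1)I^i\subseteq I^{i+1}$, so $\psi^{p^j}$ acts trivially on $\Sigma/D_{p^j}$. Hence $|\Sigma/D_{p^j}|=p^{O(j)}$, and $D_i=D_{i+1}$ for some $i$. By Lazard's criterion \cite[Theorem 11.4]{DDMS}, $\Sigma$ has finite rank.

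Finally, $\psi$ has finitely many fixed points on $\Sigma$, so $1$ is not an eigenvalue on its Lie algebra. Every automorphism of a nonzero semisimple Lie algebra in characteristic $0$ has the eigenvalue $1$ \cite{BM55}. So the Lie algebra is solvable.
\end{proof}

\begin{proposition}\label{prop:curves}
In the situation of \eqref{lem:p}, assume also that $\dim H^1(X',\bF_\ell)$ is bounded over all covers $X'$ and all $\ell\neq p$. Let $C\to X$ be a map from a smooth projective curve. Suppose that for every cover $X'$, the Albanese morphism of $X'$ contracts each component of $C\times_XX'$. Then $\pi_1(C)$ has finite image in $\Gamma=\pi_1(X)$.
\end{proposition}

\begin{proof}
We replace $X$ and $C$ by covers whenever convenient. The group $\Gamma$ is finitely generated. By the assumption and \eqref{lem:p}, all its Sylow subgroups have rank at most some integer $\rho\geq1$.

\smallskip
\emph{We may assume that $\Gamma=\prod_\ell\Gamma_\ell$ is pronilpotent.} Some open normal subgroup meets a Sylow pro-$2$ subgroup inside its Frattini subgroup. By Tate's theorem \cite{Tat64} it has a normal $2$-complement, so it is prosolvable by the Feit--Thompson theorem. Thus we may assume that the chief factors of $\Gamma$ are vector spaces of dimension at most $\rho$. By Mal'cev's theorem \cite[Chapter 3]{Weh73}, $\Gamma$ acts on each of them through a group with an abelian subgroup of bounded index. After passing to an open subgroup, $N=[\Gamma,\Gamma]$ therefore centralizes a chief series, and so $N=\prod N_\ell$ is pronilpotent.

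At most $\rho$ characters of $\Gamma^{\rm ab}$ occur in the Frattini quotient of $N_\ell$ over $\overline\bF_\ell$, and a Frobenius element $\phi$ permutes them. So all of them, for all $\ell$, factor through $\Gamma^{\rm ab}/(\phi^{\rho!}-1)$. This group is finite, because $\Gamma^{\rm ab}$ is an extension of the Tate module of the Albanese variety by a finite group. The corresponding open subgroup acts on each $N_\ell$ through a pro-$\ell$ group, so it is pronilpotent.

\smallskip
\emph{For large $\ell$, the group $\Gamma_\ell$ is nilpotent and $\pi_1(C)$ has trivial image in it.} Let $\gamma_i$ be the lower central series of $\Gamma_\ell$. For large $\ell$, the quotient $\gamma_1/\gamma_2$ is the $\ell$-adic Tate module of the Albanese variety. So $\gamma_i/\gamma_{i+1}$ is killed by $\chi_i(\phi)$, where $\chi_i$ is an integer polynomial, independent of $\ell$, whose roots have weight $i$. For large $\ell$, the $\chi_i$ with $i\leq2\rho+1$ are pairwise coprime modulo $\ell$. Then the abelian group $\gamma_{\rho+1}/\gamma_{2\rho+2}$ is the direct sum of its $\rho+1$ graded pieces. One of them must vanish, so $\gamma_{2\rho+1}=1$.

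The image of $\pi_1(C)$ lies in $\gamma_2$. If it were nontrivial, the $\ell$-adic Tate module of the Jacobian of $C$ would have a nonzero $\phi$-equivariant map to some $\gamma_i/\gamma_{i+1}$ with $2\leq i\leq2\rho$. For large $\ell$, the weights exclude this in the same way.

\smallskip
\emph{For every $\ell$, the Lie algebra $\fg$ of $\Gamma_\ell$ is solvable.} For $\ell=p$ this is part of \eqref{lem:p}, so let $\ell\neq p$. Spread out $Z=Y/G$, whose fundamental group is $\Gamma$, and let $Z_s=Y_s/G$ be a general closed fiber. The specialization map $\Gamma\to\pi_1(Z_{\bar s})$ is surjective. By constructibility, specialization is bijective on $H^1(-,\bF_\ell)$ and $H^2(-,\bF_\ell)$. The second cohomology of the pro-$\ell$ fundamental group embeds in that of the variety. So the pro-$\ell$ completion of $\pi_1(Z_{\bar s})$ is $\Gamma_\ell$, by the five-term exact sequence.

Suppose that $\fg$ is not solvable. Conjugation on $\fg/{\rm rad}(\fg)$ gives a lisse sheaf on $Z_s$ with infinite semisimple geometric monodromy. Some irreducible $\overline\bQ_\ell$-constituent $\mathcal F$ has infinite geometric monodromy. After a constant twist, its determinant has finite order \cite[1.3.4]{Del80}. Such a sheaf has a semisimple lisse $\overline\bQ_{\ell'}$-companion, with the same characteristic polynomials of Frobenius, for every $\ell'\neq p$. This is the theorem of Lafforgue and Drinfeld, extended by Zheng \cite{Zhe19} to coarse moduli spaces of smooth stacks such as $Z_s$. For large $\ell'$, the geometric monodromy of the companion is virtually a quotient of an open subgroup of $\Gamma_{\ell'}$. So it is virtually nilpotent, and hence finite by \cite[1.3.9]{Del80}. Chebotarev's theorem, applied on a cover where the companion is geometrically constant, shows that $\mathcal F$ has finite geometric monodromy. This is a contradiction.

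\smallskip
\emph{For every $\ell$, the image of $\pi_1(C)$ in $\Gamma_\ell$ is finite.} We argue as in Grothendieck's unipotence theorem \cite[1.3.8]{Del80}. Let $\fh\subseteq\fg$ be the Lie algebra of the image. Then $\fg^{\rm ab}$ and $\fh^{\rm ab}$ are quotients of the rational Tate modules of the Albanese varieties of covers of $X$ and of $C$. So $\fh\subseteq[\fg,\fg]$ by assumption, and both quotients have weight $1$ for a suitable $\phi$.

Grade $\fg\otimes\overline\bQ_\ell$ by weights, using an embedding $\overline\bQ_\ell\subset\mathbb C$. Elements of weight $1$ are ad-nilpotent. As $\fg$ is solvable, they lie in the nilradical, and so does $[\fg,\fg]$. Hence $\fg$ is nilpotent and generated in weight $1$, and $[\fg,\fg]$ has weights at least $2$. Thus $\fh^{\rm ab}=0$, and so $\fh=0$.

The image of $\pi_1(C)$ is the product of its images in the $\Gamma_\ell$. These are finite and almost all trivial.
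\end{proof}

\begin{lemma}\label{lem:HPZ}
Let $X$ be a normal projective variety with $\kappa(K_X)\leq0$, whose Albanese morphism $a:X\to A$ is generically finite. Then $a$ is birational.
\end{lemma}

\begin{proof}
For smooth $X$ this is \cite[Theorem 0.3]{HPZ19}, and we follow that proof. By \cite[Proposition 1.4]{HPZ19}, which is stated for normal varieties, $a$ is separable. Next, \cite[Lemmas 1.3, 2.2, 2.3 and Theorem 3.1]{HPZ19} show that $a$ is surjective. They also give a generically surjective map $V_0\to a_*\omega_X$ from a vector bundle that is trivialized by an isogeny $B\to A$. These steps use three facts about $X$: the Frobenius trace on $a_*\omega_X$ is surjective at the generic point of $a(X)$, sections of twists of $\omega_X$ can be multiplied, and $h^0(mK_X)\leq1$ for all $m>0$. All three hold here.

As $a$ is separable and factors through no nontrivial \'etale isogeny, $X\times_AB$ is irreducible and generically reduced. Let $f:\widetilde X\to X$ be the finite morphism from its normalization. By flat base change, $h^0(f^*K_X)\geq\deg a$. Since $\kappa(f^*K_X)\leq0$, we get $\deg a=1$.
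\end{proof}

\begin{proposition}\label{prop:Lk}
Suppose that $\pi_1(X)$ is generically large, that $\kappa(K_X)\leq0$, and that $L(X_1)=k$ for some model $X_1$. Then $X$ has a cover whose Albanese morphism is birational.
\end{proposition}

\begin{proof}
The condition $L(X_1)=k$ survives extension of $k$, because functions and effective divisors can be specialized. So we may assume that $k$ is uncountable, and that $X_1$ satisfies $(*)$. By \eqref{lem:forms} and \eqref{prop:rank}, we can apply \eqref{prop:curves} to the covers of $X_1$.

Choose a cover $X_1'$ whose Albanese image has the largest possible dimension. Suppose that a curve through a very general point is contracted by its Albanese morphism. By maximality, the components over this curve are contracted on all further covers. Then \eqref{prop:curves} contradicts generic largeness. So $X_1'$ has maximal Albanese dimension, and by \eqref{lem:HPZ} it maps birationally to an abelian variety $A$.

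This map is an isomorphism outside codimension $2$ in $A$. By purity, $\pi_1(X_1')$ is a quotient of $\pi_1(A)$, so it is abelian. As $\pi_1(X_1)\to\pi_1(X)$ is surjective, some cover $X'$ of $X$ has abelian fundamental group. A curve contracted by the Albanese morphism of $X'$ has finite image in this group. Hence $X'$ has maximal Albanese dimension, and \eqref{lem:HPZ} applies again.
\end{proof}

\begin{proof}[Proof of \eqref{t1} and \eqref{t2}]
We use induction on $\dim X$, over all algebraically closed fields. Choose a model on which $L=L(X_1)$ has the least transcendence degree. Then $L$ is the same on all higher models. By flattening \cite[Theorem 5.2.2]{RG71}, we may assume that there is an equidimensional morphism $g:X_1\to Z$, where $Z$ is normal and projective and $k(Z)=L$. Then $g_*\sO_{X_1}=\sO_Z$, and Weil divisors on $Z$ can be pulled back.

Write $K=K_{X_1}$, let $X_L$ be the generic fiber, and let $H_Z$ be very ample. The divisor $g^*H_Z$ is bounded by the sum of the polar divisors of the affine coordinates of $Z$. So $cK-g^*H_Z$ is pseudo-effective for $c\gg0$.

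\smallskip
\emph{The fibers.} We have $\kappa(K|_{X_L})\leq0$. Otherwise some $mK+bg^*H_Z$ would have two sections whose ratio is not in $L$, although its poles are numerically bounded by a multiple of $K$. Let $F$ be the normalization of the reduced geometric generic fiber. By \cite[Theorem 1.1]{PW22}, the pullback of $K$ to $F$ is linearly equivalent to $K_F$ plus an effective divisor. Hence $\kappa(K_F)\leq0$. There is therefore a cover $F'\to F$ whose Albanese morphism $a:F'\to A$ is birational. This follows from induction if $L\neq k$, and from \eqref{prop:Lk} if $L=k$. It proves part (2) of \eqref{t2}.

Let $\nu:F'\to X_L$ be the natural map. Then $\nu^*K\sim R+C$, where $C\geq0$, and $R\geq0$ is supported on exactly the $a$-exceptional divisors. The divisor $a^*a_*C$ is bounded by a multiple of $R+C$. Nonzero effective divisors on $A$ have positive Iitaka dimension, so $a_*C=0$. Taking norms, we find a divisor $D\sim cK$, with $c\gg0$, such that $D|_{X_L}\geq0$ and $\nu^*D$ is $a$-exceptional.

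After multiplying $c$ by a positive integer, write $D=g^*B+E$. Here $B$ is integral, $E\geq0$, and over each prime divisor of $Z$ there is a prime divisor that is not a component of $E$.

\smallskip
\emph{We claim that for each effective ample $H$ on $X_1$ there is an ample $H_2$ such that}
\begin{equation}\label{eq:descent}
H^0(mE+g^*B'+jH)\subseteq H^0(g^*B'+jH_2)
\end{equation}
\emph{inside $k(X)$, for all $m\geq0$, $j\geq1$ and all divisors $B'$ on $Z$.} For statements of this kind over $\mathbb C$, see \cite[Chapters III and V]{Nak04}.

Let $h\neq0$ belong to the left side. Choose an ample Cartier divisor $H_1\geq H$ with $\nu^*H_1\geq a^*a_*\nu^*H$. Pushing forward to $A$ and pulling back shows that $\ddiv h+jH_1\geq0$ on $X_L$. It remains to treat the finitely many prime divisors $P\subset Z$ lying under vertical components of $E$.

Localize at $P$, and let $t$ be a uniformizer. Multiplying $h$ by a power of $t$, we may assume $B'=0$. Let $Q_0$ be a component of $g^*P$ that is not in $E$. Let $b\geq0$ be minimal such that $t^bh$ is a section of $jH_1$. This section has order at least $b$ along $Q_0$. If $b>0$, it has order less than $\ord_Qt$ along some component $Q$ of $g^*P$.

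The section ring of $H_1$ over $\sO_{Z,P}$ is normal and excellent. Each component $Q$ defines a divisorial valuation centered at its homogeneous maximal ideal, given on sections of degree $j$ by $\ord_Q+j$. By the Izumi--Rees theorem \cite{HS01}, any two divisorial valuations centered at the closed point of a normal excellent local domain are bounded by multiples of each other. Hence $b\leq c_1j$, with $c_1$ independent of $h$, $m$, $j$ and $B'$. Any ample $H_2\geq H_1+c_1\sum_Pg^*P$ proves the claim.

\smallskip
\emph{The base.} The divisor $E+g^*(B-H_Z)$ is pseudo-effective. By \eqref{eq:descent}, $g^*(B-H_Z)+\epsilon H_2$ is $\bQ$-effective for all $\epsilon>0$. Intersecting with $\dim F$ general hyperplanes and pushing forward, we see that $B-H_Z$ is pseudo-effective. So $B-\frac12H_Z$ is $\bQ$-effective, and hence so is $D-\frac12g^*H_Z$. This proves part (1) of \eqref{t2}. Again by \eqref{eq:descent},
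\[
h^0(mD+H)\leq h^0(mg^*B+H_2)=O(m^{\dim Z}),
\]
which proves part (3). If $X$ is smooth, then $K_{X_1/X}$ is effective and exceptional, and the last sentence of \eqref{t2} follows.

Finally, $\kappa(K_X)\geq\kappa(K_{X_1})=\dim Z\geq0$. If $\kappa(K_X)=0$, then $L=k$, and \eqref{prop:Lk} completes the proof of \eqref{t1}.
\end{proof}

\begin{thebibliography}{HPZ19}
\bibitem[AI20]{AI20} {\sc F. Ambro and A. Ito}, {\it Successive minima of line bundles}, Adv. Math. 365 (2020).
\bibitem[Bau25]{Bau25} {\sc J. Baudin}, {\it Effective characterization of ordinary abelian varieties, and beyond}, arXiv:2510.19706.
\bibitem[BM55]{BM55} {\sc A. Borel and G. D. Mostow}, {\it On semi-simple automorphisms of Lie algebras}, Ann. of Math. 61 (1955).
\bibitem[CDY25]{CDY25} {\sc B. Cadorel, Y. Deng and K. Yamanoi}, {\it Hyperbolicity and fundamental groups of complex quasi-projective varieties (III): applications}, arXiv:2512.20360.
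\bibitem[CP11]{CP11} {\sc F. Campana and T. Peternell}, {\it Geometric stability of the cotangent bundle and the universal cover of a projective manifold}, Bull. Soc. Math. France 139 (2011).
\bibitem[CP19]{CP19} {\sc F. Campana and M. P\u{a}un}, {\it Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem[DDMS]{DDMS} {\sc J. Dixon, M. du Sautoy, A. Mann and D. Segal}, {\it Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.
\bibitem[Del80]{Del80} {\sc P. Deligne}, {\it La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[dJ96]{dJ96} {\sc A. J. de Jong}, {\it Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem[DY24]{DY24} {\sc Y. Deng and K. Yamanoi}, {\it Linear Shafarevich conjecture in positive characteristic, hyperbolicity and applications}, arXiv:2403.16199.
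\bibitem[EKL95]{EKL95} {\sc L. Ein, O. K\"uchle and R. Lazarsfeld}, {\it Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
\bibitem[Gro85]{Gro85} {\sc M. Gros}, {\it Classes de Chern et classes de cycles en cohomologie de Hodge--Witt logarithmique}, M\'em. Soc. Math. France 21 (1985).
\bibitem[HP16]{HP16} {\sc C. Hacon and Zs. Patakfalvi}, {\it On the characterization of abelian varieties in characteristic $p>0$}, arXiv:1602.01791.
\bibitem[HPZ19]{HPZ19} {\sc C. Hacon, Zs. Patakfalvi and L. Zhang}, {\it Birational characterization of abelian varieties and ordinary abelian varieties in characteristic $p>0$}, Duke Math. J. 168 (2019). Numbering as in arXiv:1703.06631.
\bibitem[HS01]{HS01} {\sc R. H\"ubl and I. Swanson}, {\it Discrete valuations centered on local domains}, J. Pure Appl. Algebra 161 (2001).
\bibitem[Ill79]{Ill79} {\sc L. Illusie}, {\it Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
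\bibitem[KK12]{KK12} {\sc K. Kaveh and A. Khovanskii}, {\it Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).
\bibitem[KM74]{KM74} {\sc N. Katz and W. Messing}, {\it Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).
\bibitem[Kol95]{Kol95} {\sc J. Koll\'ar}, {\it Shafarevich maps and automorphic forms}, Princeton University Press, 1995.
\bibitem[KV80]{KV80} {\sc Y. Kawamata and E. Viehweg}, {\it On a characterization of an abelian variety in the classification theory of algebraic varieties}, Compositio Math. 41 (1980).
\bibitem[MS14]{MS14} {\sc M. Musta\c{t}\u{a} and K. Schwede}, {\it A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014).
\bibitem[Nak04]{Nak04} {\sc N. Nakayama}, {\it Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.
\bibitem[PW22]{PW22} {\sc Zs. Patakfalvi and J. Waldron}, {\it Singularities of general fibers and the LMMP}, Amer. J. Math. 144 (2022).
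\bibitem[RG71]{RG71} {\sc M. Raynaud and L. Gruson}, {\it Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).
\bibitem[Tat64]{Tat64} {\sc J. Tate}, {\it Nilpotent quotient groups}, Topology 3, suppl. 1 (1964).
\bibitem[Weh73]{Weh73} {\sc B. Wehrfritz}, {\it Infinite linear groups}, Springer, 1973.
\bibitem[Zhe19]{Zhe19} {\sc W. Zheng}, {\it Companions on Artin stacks}, Math. Z. 292 (2019).
\end{thebibliography}
\end{document}
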